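# Linear representations of Aut(Fₙ) and Wiegold-type conjectures for n ≥ 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$. We prove that a complex representation of the free group $F_n$ is virtually unipotent as soon as its restriction to every free factor of rank two is. We deduce the Formanek–Zelmanov–Lubotzky conjecture on linear representations of $\mathrm{Aut}(F_n)$, which we prove over every field. We also deduce the Baby Wiegold conjecture for all but finitely many simple groups of each Lie rank, Gelander's analogue of Wiegold's conjecture for compact Lie groups, and the Platonov–Potapchik conjecture for $n\ge 3$.

## 1. Introduction

Let $S$ be a nonabelian finite simple group and let $n\ge3$. Wiegold's conjecture says that $\mathrm{Aut}(F_n)$ acts transitively on the normal subgroups of $F_n$ with quotient $S$. The *Baby Wiegold conjecture* says that no such subgroup is characteristic [Lu].

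For $n=2$ both statements fail. Chen, Lubotzky and Tiep [CLT] found characteristic quotients $\mathrm{PSL}_3(q)$ and $\mathrm{PSU}_3(q)$ of $F_2$. Hanany [Ha] found alternating ones, and infinite families of arbitrarily large Lie rank. The examples of Lie type come from linear representations of a finite-index subgroup of $\mathrm{Aut}(F_2)$ in which the inner automorphisms have Zariski-dense image in a simple algebraic group.

One such representation for some $n\ge3$ would refute Wiegold's conjecture [Lu]. Formanek–Zelmanov and Lubotzky conjectured that there is none: for $n\geq 3$, the image of $\mathrm{Inn}(F_n)$ should always be virtually solvable [Ge2, Conjecture 5.1], [GL]. Landesman and Litt conjectured the opposite [LL, Conjecture 10.2.8]. We settle this question and several related ones.

A linear group is *virtually unipotent* if it has a finite-index subgroup consisting of unipotent matrices. **Throughout, $n\ge3$.**

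**Theorem A.** *Let $\rho:F_n\to \mathrm{GL}_d(\mathbb C)$. If $\rho(A)$ is virtually unipotent for every free factor $A$ of rank two, then $\rho(F_n)$ is virtually unipotent.*

**Theorem B (Formanek–Zelmanov–Lubotzky conjecture).** *Let $\Delta\le\mathrm{Aut}(F_n)$ have finite index, let $k$ be any field, and let $\Phi:\Delta\to\mathrm{GL}_d(k)$ be a representation. Then $\Phi(\Delta\cap\mathrm{Inn}(F_n))$ is virtually unipotent. Moreover, over an algebraically closed field, every semisimple representation of $F_n$ with finite $\mathrm{Out}(F_n)$-orbit has finite image.*

**Theorem C (Baby Wiegold conjecture in bounded rank).** *For each $r$ there are at most finitely many pairs $(n,S)$ such that $n\ge3$ and $S$ is a finite simple group of Lie type of rank at most $r$ which is a characteristic quotient of $F_n$.*

**Theorem D (Wiegold's conjecture for compact groups).** *Let $K$ be a compact connected semisimple Lie group. Let $\mathrm{Epi}\subset K^n$ be the set of homomorphisms $F_n\to K$ with dense image.*

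1. *Every $\rho\in\mathrm{Epi}$ maps some free factor of rank two onto a dense subgroup.*
2. *Every $\mathrm{Aut}(F_n)$-orbit in $\mathrm{Epi}$ is dense in $K^n$.*
3. *Haar measure is the only invariant Borel probability measure on $\mathrm{Epi}$.*

**Theorem E (Platonov–Potapchik conjecture for $n\ge3$).** *If $\rho:F_n\to\mathrm{GL}_d(\mathbb C)$ sends every primitive element to a unipotent matrix, then $\rho(F_n)$ is unipotent.*

### Previous results

- **Theorem B.** Formanek and Procesi [FP] proved that proper free factors have virtually solvable image. Avni and Gelander [AG] improved this to virtual unipotence for $n\ge5$ over $\mathbb C$. Landesman and Litt [LL] proved the finite-orbit statement over $\mathbb C$ in dimensions below about $\sqrt{n/2}$.
- **Theorem C.** Wiegold's conjecture is known for some groups of small rank, such as $\mathrm{PSL}_2(p)$ (Gilman) and the Suzuki groups (Evans); see [Lu]. Avni and Garion [AGa] proved it for large groups of rank $r$ when $n$ is large in terms of $r$.
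- **Theorem D.** Gelander proved ergodicity of Haar measure [Ge1] and conjectured that some proper free factor always has dense image [Ge2]. This was known for $n$ large in terms of $K$, by Cantat–Dupont–Martin-Baillon [CDM] and Cohen–Vigdorovich [CV]. For $\mathrm{SO}(3)$ it was known for all $n\ge3$ [CV].
- **Theorem E.** The conjecture comes from [PP]. The results recorded in [AG, §4] cover $d\le n+3$ and certain Jordan types.

We do not prove Wiegold's conjecture for finite groups. Theorem C is ineffective, and it says nothing about alternating groups.

### Method

We view $F_n$ as the fundamental group of a sphere with $n$ fixed punctures and one moving puncture. The representations in Theorem A form isotropic subvarieties of a character variety. The main new step is that, on an invariant isotropic subvariety, the total Monge–Ampère mass of the square root of the harmonic-map energy is a subharmonic function of the moving puncture. This mass tends to zero when punctures collide, so the subvariety must be finite.

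The proof builds on the Kähler potential of Hitchin [Hi], Toledo's plurisubharmonicity of energy [To], and monotonicity formulas of Lelong–Demailly type. A linear prototype of Theorem A is the theorem of Boggi–Putman–Salter [BPS] that lifts of pairs of pants generate the rational homology of a finite cover. The use of singular fibres in §3 follows Bogomolov–Katzarkov [BK].

## 2. Preliminaries

### 2.1. Virtual unipotence

By Burnside's trace argument, an absolutely irreducible subgroup of $\mathrm{GL}_d$ whose eigenvalues are all $N$-th roots of unity is finite, of order bounded in terms of $d$ and $N$. Only finitely many roots of unity have degree at most $d$ over a given finitely generated field. Hence the following are equivalent for a finitely generated linear group:

- it is virtually unipotent;
- all eigenvalues of its elements are roots of unity;
- its semisimplification is finite.

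### 2.2. A family of surfaces

Fix $M=\mathbb P^1\setminus\{z_1,\dots,z_n\}\subset\mathbb C$, and put $\Sigma_\lambda=M\setminus\{\lambda\}$ for $\lambda\in M$. A point $\tau$ of the universal cover $\widetilde M$ above $\lambda$ determines an identification $\pi_1\Sigma_\lambda=F_n$, up to conjugation. The group $\Gamma=\pi_1M$ acts on $F_n$ by outer automorphisms, preserving the conjugacy class of the loop around each puncture.

For each $j$, choose a Möbius coordinate $z$ in which $z_j=0$ and the other $z_i$ lie in $|z|>2$. For small $\lambda$, the surface $\Sigma_\lambda$ is the union of
$$U_1=\Sigma_\lambda\cap\{|z|\le2|\lambda|\},\qquad U_2=\Sigma_\lambda\cap\{|z|\ge1\},$$
and a flat cylinder, the *neck*, of circumference $2\pi$ and length $L=-\log(2|\lambda|)$. The conformal types of $U_1,U_2$ do not depend on $\lambda$. Their fundamental groups generate $F_n$ and are free factors of ranks $2$ and $n-1$. Both are proper because $n\ge3$.

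Choose a continuous lift to $\widetilde M$ of the slit region $\{L\ge2,\ 0\le\arg\lambda<2\pi\}$. We call these lifted points *standard*.

### 2.3. Harmonic metrics

Let $(V,D)$ be the flat bundle on $\Sigma_\lambda$ with monodromy $\rho$. A Hermitian metric $h$ on $V$ is an equivariant map to the nonpositively curved symmetric space $\mathcal P=\mathrm{GL}_d(\mathbb C)/\mathrm U(d)$. It gives a decomposition $D=\nabla+\Psi$, with $\nabla$ unitary and $\Psi$ a Hermitian-valued one-form. The energy of $h$ is
$$\|\Psi\|^2=\int\operatorname{tr}(\Psi\wedge*\Psi).$$
Let $E(\rho,\tau)$ be the infimum of the energy over locally Lipschitz metrics. A $K$-quasiconformal change of structure changes $E$ by a factor of at most $K$. We use the following standard facts [Co, KS].

- **(H1)** If $\rho$ is irreducible, $|\det\rho|=1$ and $E<\infty$, then the infimum is attained by a smooth harmonic metric, unique up to a constant factor.
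- **(H2)** For a harmonic metric, $\Psi$ and its derivatives are bounded on compact sets in terms of the energy, locally uniformly in $\tau$.
- **(H3)** The distance between two harmonic maps to $\mathcal P$ is subharmonic.

### 2.4. Shafarevich morphisms

We use the following consequence of the existence of Shafarevich morphisms. See [DYK, Theorem 3.49] in characteristic zero and [DY, Theorem A] in positive characteristic. Both build on work of Katzarkov–Ramachandran and Eyssidieux.

**(Sh)** *Let $\mathcal Z$ be a smooth complex projective variety and let $\sigma:\pi_1\mathcal Z\to\mathrm{GL}_r(k)$. Assume either that $k=\mathbb C$ and the image has reductive Zariski closure, or that $\operatorname{char}k>0$. Let $T\subset\mathcal Z$ be connected and Zariski closed. If $\sigma$ has finite image on the fundamental group of the normalization of each irreducible component of $T$, then it has finite image on $\pi_1T$.*

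## 3. Finite orbits

**Proposition 3.1.** *Let $k$ be $\mathbb C$ or an algebraically closed field of positive characteristic. Let $\rho:F_n\to\mathrm{GL}_d(k)$ be irreducible, with finite $\Gamma$-orbit up to conjugacy and finite image on every proper free factor. Then $\rho$ has finite image.*

*Proof.* Let $\mathcal C=\{(\lambda,z)\in M\times M:z\ne\lambda\}$, so that $\pi_1\mathcal C$ is an extension of $\Gamma$ by $F_n$. By Schur's lemma, the projectivization of $\rho$ extends to a representation $\sigma:\Pi\to\mathrm{PGL}_d(k)$ of a finite-index normal subgroup $\Pi\le\pi_1\mathcal C$.

Let $\overline{\mathcal C}$ be the blow-up of $\mathbb P^1\times\mathbb P^1$ at the points $(z_j,z_j)$. Its fibre over $z_j$ has two components $T_1,T_2$. They have neighbourhoods $W_1,W_2$ with
$$\pi_1(W_i\cap\mathcal C)=\langle g_i\rangle\times\pi_1U_i.$$
Here $g_1$ rotates $\lambda$ with $z/\lambda$ fixed, and $g_2$ rotates $\lambda$ with $z$ fixed.

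The elements $g_1,g_2$ commute and differ by the loop around the neck, which has finite order under $\rho$. Hence $\sigma(g_1^e)=\sigma(g_2^e)$ for some $e>0$. This element centralizes both $\sigma(\pi_1U_i)$, and therefore $\sigma(F_n)$. The centralizer of $\sigma(F_n)$ embeds in $\mathrm{Hom}(F_n,\mu_d)$, so it is finite. Thus $\sigma$ has finite image on $\Pi\cap\pi_1(W_i\cap\mathcal C)$. The same holds for all conjugates of these subgroups, and they form finitely many $\Pi$-conjugacy classes.

The group $\sigma(\Pi)$ is residually finite by Malcev's theorem. After replacing $\Pi$ by a smaller finite-index normal subgroup, we may therefore assume that all these finite images are trivial.

Let $\mathcal Z\to\overline{\mathcal C}$ be a smooth projective compactification of the cover of $\mathcal C$ defined by $\Pi$. Every local fundamental group along $\overline{\mathcal C}\setminus\mathcal C$ is conjugate into some $\pi_1(W_i\cap\mathcal C)$. So $\sigma$ descends to $\pi_1\mathcal Z$. If $k=\mathbb C$, its image has reductive closure, since it has finite index in an irreducible group.

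Let $T$ be a connected component of the fibre of $\mathcal Z$ over $z_1$. Each irreducible component of $T$ lies over $W_1$ or $W_2$, where the monodromy is trivial. By (Sh), $\sigma(\pi_1T)$ is finite. A neighbourhood of $T$ retracts onto $T$ and contains a connected component of a nearby fibre. Hence $\sigma(\Pi\cap F_n)$ is finite. Finally, $\det\rho$ has finite order on each basis element, so $\rho(F_n)$ is finite. ∎

## 4. The energy function

Fix $N$ and $d$. Let $Y\subset\mathrm{Hom}(F_n,\mathrm{GL}_d(\mathbb C))/\!/\mathrm{GL}_d(\mathbb C)$ consist of the classes such that every element of every proper free factor has all its eigenvalues in $\mu_N$. This set is Zariski closed and $\Gamma$-invariant.

Embed $Y$ in an affine space using homogeneous generators of the conjugation invariants of the $2n$ matrices $\rho(x_i)^{\pm1}$, where $x_1,\dots,x_n$ is a basis of $F_n$. Every $x\in Y$ has a semisimple representative with
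$$\|\rho\|:=\max_i\|\rho(x_i)^{\pm1}\|\le C(1+|x|).$$
Indeed, the tuples of minimal norm in their orbits form a closed cone on which these invariants vanish simultaneously only at $0$ (Kempf–Ness).

### 4.1. Decay when punctures collide

**Lemma 4.1.** *There is a constant $C$ such that, for irreducible $x\in Y$ and standard $\tau$,*
$$\sqrt{E(x,\tau)}\le CL^{-1/2}\big(\log L+\log(1+|x|^2)\big).$$

*Proof.* Choose $\rho$ as above and put $\epsilon=1/L$. Take an orthonormal basis adapted to a composition series of $\rho|_{\pi_1U_i}$. By §2.1, the diagonal blocks generate finite groups of bounded order, so their elements have norm at most $\|\rho\|^C$. Average the Hermitian forms to make these blocks unitary. Then rescale the blocks to make the off-diagonal entries of a fixed generating set $O(\epsilon)$. This gives a point $p_i\in\mathcal P$, within $C\log(L\|\rho\|)$ of the origin, which the generators of $\pi_1U_i$ move by $O(\epsilon)$.

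On a compact core of $U_i$, send the vertices of a fixed triangulation equivariantly to the orbit of $p_i$, and extend by geodesics. This has energy $O(\epsilon^2)$. We arrange that each boundary circle, with monodromy $g$, maps to a geodesic segment $[q,gq]$.

Across the neck, interpolate by geodesics. By convexity of the distance function, the energy there is
$$O\big(L\epsilon^2+L^{-1}\log^2(L\|\rho\|)\big).$$

It remains to fill each cusp $S^1\times[0,\infty)$. Choose a $q$-orthonormal basis in which its monodromy $g$ is upper triangular. The diagonal entries have modulus one and $g^*g=1+O(\epsilon)$, so the other entries are $O(\epsilon)$. Define $q(y)$ by giving the $l$-th basis vector length $(1+\epsilon y)^l$. Both $|q'(y)|$ and $\operatorname{dist}(q(y),gq(y))$ are $O(\epsilon/(1+\epsilon y))$. Mapping the circle at height $y$ to $[q(y),gq(y)]$ costs total energy $O(\epsilon)$.

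Adding these estimates proves the lemma. ∎

In particular, $E(x,\tau)$ is finite for every $\tau$, and (H1) applies.

### 4.2. Isotropy

Call a complex submanifold $X^\circ\subset Y$ *admissible* if its points are irreducible and the conjugacy classes of the monodromies around the punctures are locally constant on it. We allow $X^\circ$ to be a point.

Fix $\tau$, write $\Sigma$ for the surface, and let $s$ be holomorphic coordinates centred at a point of an admissible $X^\circ$. Near the punctures, the corresponding flat bundles are isomorphic, holomorphically in $s$. Extend these isomorphisms by a partition of unity. This realizes the family, for small $s$, as flat connections
$$D_s=D+a_s$$
on a fixed bundle $V$. The form $a_s$ is holomorphic in $s$, vanishes at $s=0$, and is supported in a fixed compact set.

**Lemma 4.2.** *For all $j,l$, the forms $a=\partial_{s_j}a_s$ and $a'=\partial_{s_l}a_s$ satisfy $\int_\Sigma\operatorname{tr}(a\wedge a')=0$.*

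*Proof.* The integral is holomorphic in $s$, so it suffices to treat a nonempty open set of parameters.

Cut $\Sigma$ along circles into $n+1$ cusps and two compact pieces isotopic to the cores of $U_1,U_2$. On each piece $W$, the character takes values in a fixed finite set, so it is independent of $s$. Let $J\subset\mathbb C[\pi_1W]$ be the kernel of its trace form. Then
$$V\supset JV\supset J^2V\supset\cdots$$
is a finite filtration by flat subbundles. Its graded bundle is the semisimplification, which has finite monodromy and is independent of $s$ up to isomorphism.

Restrict to an open set of $s$ on which all these filtrations have constant ranks, and the two filtrations at each cutting circle have constant relative position. Pairs of flags in a given relative position form one $\mathrm{GL}_d$-orbit. So, by a partition of unity, the $s_j$-derivatives of all the filtrations are induced by one compactly supported section $\zeta$ of $\mathrm{End}\,V$. Replace $a$ by $a+D_s\zeta$, and modify $a'$ likewise. The integral is unchanged. On each piece, both forms now preserve the filtration, and the induced forms $\mathrm{gr}\,a$ and $\mathrm{gr}\,a'$ are exact.

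Write $\mathrm{gr}\,a=D_s\eta$ on $W$. By Stokes' theorem,
$$\int_W\operatorname{tr}(a\wedge a')=\int_{\partial W}\operatorname{tr}(\eta\,\mathrm{gr}\,a').$$
On a boundary circle $\gamma$, the forms $\mathrm{gr}\,a$ and $\mathrm{gr}\,a'$ also preserve the filtration induced from the neighbouring piece. The endomorphisms preserving that filtration have a flat complement, because the graded monodromy is finite. Thus $\eta|_\gamma$ is the sum of a filtration-preserving section and a flat section. The flat section contributes zero, since $\mathrm{gr}\,a'$ is exact.

The contribution of $\gamma$ is therefore $\int_\gamma\operatorname{tr}(\bar\eta\,\bar a')$. Here $\bar a,\bar a'$ are the exact forms induced on the bundle bigraded by the two filtrations, and $\bar\eta$ is any primitive of $\bar a$. This expression is the same from both sides of $\gamma$, apart from orientation. So all contributions cancel. ∎

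### 4.3. Second variation

Let $t_1+it_2$ be the standard coordinate of $M\subset\mathbb C$. Unless stated otherwise, $\partial$ acts along $X^\circ$.

**Lemma 4.3.** *Let $X^\circ$ be admissible. Then $E$ is locally $C^{1,1}$ on $X^\circ\times\widetilde M$, and $\omega=i\partial\bar\partial E$ is positive definite. Write $|\partial f|^2=\sum E^{j\bar l}f_jf_{\bar l}$, where $(E^{j\bar l})$ is the inverse of the complex Hessian. Then*
$$|\partial E|^2\le2E,\qquad 0\le c:=\sum_{l=1}^2\big(E_{t_lt_l}-|\partial E_{t_l}|^2\big)\le CE. \tag{1}$$
*The constant $C$ is independent of $x$ and locally bounded in $\tau$.*

*Proof.* Fix $(x,\tau)$, with harmonic metric $h$ and $D=\nabla+\Psi$. Let $(\cdot,\cdot)$ be the real $L^2$ inner product on $\mathrm{End}\,V$-valued one-forms. Let $\alpha^+$ and $\alpha^-$ denote the Hermitian and anti-Hermitian parts of such a form.

Identify $\Sigma_{\lambda+t}$ with $\Sigma_\lambda$ by $z\mapsto z+t\varphi(z)$, where $\varphi$ is a bump function equal to $1$ near $\lambda$. The Beltrami coefficient is compactly supported and holomorphic in $t$. If $S_t$ is the corresponding traceless symmetric operator on $T^*\Sigma$, the new squared norm of a one-form $\alpha$ is $(G_t\alpha,\alpha)$, where
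$$G_t=(1+S_t)(1-S_t)^{-1}=1+2S_t+2S_t^2+O(|t|^3).$$
Let $a$ be the linear part of $a_s$, and let $\beta=t_1\beta_1+t_2\beta_2$ be the linear part of $S_t\Psi$. The $\beta_l$ are Hermitian, $\beta_2=\pm*\beta_1$, and $\|\beta_l\|^2\le CE$.

Let $\mathcal G$ be the real vector space of smooth bounded Hermitian endomorphisms $\xi$ with $D\xi\in L^2$.

**Step 1: continuity of the minimizer.** Write the minimizer at $(s,t)$ as $h(e^\xi\cdot,e^\xi\cdot)$, normalized by $\operatorname{tr}\xi=0$ at a base point. We claim that $\xi\in\mathcal G$ and that $\|\xi\|_\infty\to0$ as $(s,t)\to0$.

Using $h$ as a competitor gives $\limsup E(s,t)\le E(0,0)$. By (H2), the generators move the value of the minimizer at the base point by a bounded amount. These values stay bounded. Otherwise a rescaled limit would be a nonzero degenerate Hermitian form with invariant kernel, contradicting irreducibility. By (H2), Fatou's lemma and uniqueness, $\xi\to0$ on compact sets.

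On the cusps, the connection and conformal structure are unchanged. There $|\xi|$ is subharmonic by (H3), and it has finite Dirichlet integral. Such a function on a half-cylinder is bounded by its boundary maximum $b$. Indeed, the circle means of $(|\xi|-b)_+$ are nonnegative and convex, vanish initially, and have square-integrable derivative. Thus $\|\xi\|_\infty\to0$.

Finally, the Hermitian part of $e^\xi De^{-\xi}$ is
$$\cosh(\operatorname{ad}\xi)\Psi-\frac{\sinh(\operatorname{ad}\xi)}{\operatorname{ad}\xi}\nabla\xi.$$
It lies in $L^2$, so $\nabla\xi$ and $D\xi$ do too.

**Step 2: expansion.** For any $\xi\in\mathcal G$,
$$e^\xi D_se^{-\xi}=D+e^{\operatorname{ad}\xi}a_s-\sum_{l\ge0}\frac{(\operatorname{ad}\xi)^l}{(l+1)!}D\xi.$$
Minimality of $h$ gives $(\Psi,D\xi)=0$. We also have $(D\xi)^-=[\Psi,\xi]$, so $(\Psi,[\xi,\alpha])=-((D\xi)^-,\alpha)$ for every $\alpha$. For small $\|\xi\|_\infty$, the energy of $h(e^\xi\cdot,e^\xi\cdot)$ at $(s,t)$ is therefore
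$$E(0,0)+2(\Psi,a_s)+2(S_t\Psi,\Psi)+Q+\text{error},$$
where
$$\begin{aligned}Q&=-2\big((D\xi)^-,a-\tfrac12D\xi\big)+\|(a-D\xi)^+\|^2+4(\beta,a-D\xi)+2\|\beta\|^2\\&=\|a+2\beta-D\xi\|^2-\|a^-\|^2-2\|\beta\|^2.\end{aligned}$$
The error is $O\big((|s|+|t|+\|\xi\|_\infty)(|s|+|t|+\|D\xi\|)^2\big)$.

For the minimizer, Step 1 and comparison with $\xi=0$ give $\|D\xi\|=O(|s|+|t|)$. This gives the lower bound in
$$E(s,t)=E(0,0)+2(\Psi,a_s)+2(S_t\Psi,\Psi)+\inf_{\xi\in\mathcal G}Q+o(|s|^2+|t|^2). \tag{2}$$
For the upper bound, use almost minimizing $\xi$ depending real-linearly on $(s,t)$.

Thus $E$ has a second-order expansion at every point, and by Step 1 its coefficients are locally bounded. Restricting to lines shows that $E$ is locally semiconvex and semiconcave, hence $C^{1,1}$. The second and third terms of (2) are pluriharmonic in $s$ and $t$ respectively.

**Step 3: the quadratic term.** Let $B_{\mathbb R}$ be the $L^2$-closure of $D\mathcal G$. For $\xi,\eta\in\mathcal G$, cyclicity of the trace gives
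$$(D\xi,iD\eta)=\big(\Psi,D(i[\eta,\xi])\big)=0.$$
So $B=B_{\mathbb R}\oplus iB_{\mathbb R}$ is an orthogonal sum. For any symmetric operator $S$ on $T^*\Sigma$,
$$(S\Psi,iD\xi)=i\int\sum_{j,l}S_{jl}\operatorname{tr}([\Psi_j,\Psi_l]\xi)=0.$$
Hence $\Psi\perp B$ and $\beta\perp iB_{\mathbb R}$.

Write $P$ for orthogonal projections and put $a^\perp=a-P_Ba$. Then
$$\inf Q=\big(\|a\|^2-\|P_{B_{\mathbb R}}a\|^2-\|a^-\|^2\big)+4(a^\perp,\beta)+2\|\beta\|^2-4\|P_B\beta\|^2.$$
Averaging the bracket over $a$ and $ia$ gives
$$\sum E_{j\bar l}s_j\bar s_l=\tfrac12\|a^\perp\|^2.$$
This is positive for $s\ne0$. Indeed, if $a\in B$, then $a$ pairs trivially with all compactly supported closed forms. By Poincaré duality its class vanishes in $H^1(\Sigma,\mathrm{End}\,V)$, which is the tangent space of the character variety.

Let $T$ be the complex vector space of all the $a^\perp$, and put $Z=B\oplus T$. From (2) we read off
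$$|\partial E|^2=2\|P_T\Psi\|^2\le2E,\qquad|\partial E_{t_l}|^2=8\|P_T\beta_l\|^2,$$
and
$$c=8\big(\|\beta_1\|^2-\|P_Z\beta_1\|^2-\|P_Z\beta_2\|^2\big)\le CE.$$

**Step 4: positivity.** The space $Z$ is isotropic for $\int\operatorname{tr}(\alpha\wedge\alpha')$. For two forms of type $a$, this is Lemma 4.2. If one form is $D\xi$, it follows from Stokes' theorem, because $\xi$ is bounded and $\Sigma$ has exhausting cutoff functions whose differentials tend to zero in $L^2$.

Let $I\alpha=*\alpha^\dagger$, where $\dagger$ is the pointwise adjoint. This is an antilinear isometry with $I^2=-1$, and isotropy says that $Z\perp IZ$. Since $\beta_2=\pm I\beta_1$, we have $\|P_Z\beta_2\|=\|P_{IZ}\beta_1\|$. Bessel's inequality now gives $c\ge0$. ∎

## 5. Proof of Theorem A

**Proposition 5.1.** *The set $Y$ is finite.*

*Proof.* We use induction on $d$, with $N$ fixed. By the induction hypothesis, $Y$ has only finitely many reducible points.

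Suppose $\dim Y>0$. Choose $X\subset Y$ minimal among the $\Gamma$-invariant Zariski-closed subsets of positive dimension. Then $X$ has pure dimension $m\ge1$, and its proper closed invariant subsets are finite. In particular, the set $X_0$ of points where $X$ is singular, the representation is reducible, or a peripheral conjugacy class is not locally constant, is finite. Its complement $X^\circ$ is admissible.

Let $\tau$ vary in a compact disc. By Lemma 4.1 and quasiconformal comparison, $E$ is bounded near $X_0$. Fix $R_0$ above this bound. By (H2), a bound on $E$ gives a bound on $|x|$. So the sets $\{R_0\le E\le R\}$ are compact, and $E$ is unbounded on $X^\circ$. Integrations by parts on these sets are valid for $C^{1,1}$ functions, by mollification.

On $\{E>R_0\}$, put
$$d\nu=\omega^m,\qquad\delta=2-|\partial E|^2/E\in[0,2].$$

**Step 1: monotonicity.** Fix $\tau$. For $f\in C_c^\infty(R_0,\infty)$, Stokes' theorem gives
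$$\int\big(mf(E)+f'(E)|\partial E|^2\big)\,d\nu=0.$$
Consequently there is a nonnegative nondecreasing function $\mathcal A$ on $(R_0,\infty)$ with
$$E_*(|\partial E|^2d\nu)=m\mathcal A(u)\,du,\qquad E_*(d\nu)=d\mathcal A.$$
Since $|\partial E|^2=(2-\delta)E$, we obtain
$$d\big(u^{-m/2}\mathcal A(u)\big)=\tfrac12u^{-m/2}E_*(\delta\,d\nu)\ge0.$$
The function $\mathcal A$ is not identically zero, because $\omega>0$. Therefore
$$\Theta(\tau):=\lim_{u\to\infty}u^{-m/2}\mathcal A(u)\in(0,\infty],\qquad\int_{E>R_0}\delta E^{-m/2}d\nu\le2\Theta(\tau). \tag{3}$$
Since $X$ is $\Gamma$-invariant, $\Theta$ descends to a function on $M$.

**Step 2: $\Theta$ is locally bounded and tends to zero at the punctures.** By (1), $\sqrt E$ is plurisubharmonic on $\{E>R_0\}$. Choose a smooth convex nondecreasing function $f$ that is constant on $[0,\sqrt{R_0}+1]$ and equals the identity for large arguments. Put $F(u)=f(\sqrt u)$ and $\phi=F(E)$. Then $\phi$ is plurisubharmonic and is constant near $X_0$. Moreover,
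$$(i\partial\bar\partial\phi)^m=\big((F')^m+(F')^{m-1}F''|\partial E|^2\big)d\nu.$$
Its pushforward by $E$ is $d\big((F')^m\mathcal A\big)$. So its total mass is $2^{-m}\Theta(\tau)$.

Suppose $\sqrt E\le\kappa\log(1+|x|^2)+O(1)$, and put $\phi_0=2\kappa\log(1+|x|^2)$. For large $b$, a regularized maximum of $\phi+b$ and $\phi_0$ equals $\phi+b$ on any prescribed compact set and equals $\phi_0$ near infinity. By Stokes' theorem, it has the same total Monge–Ampère mass as $\phi_0$. That mass is $(2\kappa)^m$ times the finite Fubini–Study volume of $X$. Hence $\Theta(\tau)\le C\kappa^m$.

By Lemma 4.1, $\Theta\le CL^{-m/2}$ near each puncture of $M$. By quasiconformal comparison, $\Theta$ is locally bounded everywhere.

**Step 3: $\Theta$ is subharmonic as a distribution.** For $\chi\in C_c^\infty(R_0,\infty)$, put $\mathcal J(\tau)=\int\chi(E)\,d\nu$.

To compute $\partial_{t_l}^2\mathcal J$, substitute $t_l=w+\bar w$, and let $\Omega=i\partial\bar\partial E$ in the variables $(x,w)$. Integration over the fibre gives
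$$i\partial\bar\partial_w\mathcal J=\int_{X^\circ}\big(\chi'\,\Omega^{m+1}+\chi''\,i\partial E\wedge\bar\partial E\wedge\Omega^m\big).$$
Let $e_l$ be the lift of $\partial_w$ that is $\Omega$-orthogonal to the fibre. Its $\Omega$-square is $E_{t_lt_l}-|\partial E_{t_l}|^2$. Expanding in this splitting and summing over $l$ gives
$$\Delta\mathcal J=\int\Big[\big((m+1)\chi'+\chi''|\partial E|^2\big)c+\chi''\sum_l|e_lE|^2\Big]d\nu. \tag{4}$$

Choose a smooth nonincreasing function $\psi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For large $R$, take
$$\chi_R(u)=\int_u^\infty v^{-m/2-1}\psi(v/R)\,dv,$$
multiplied by a fixed cutoff that vanishes near $R_0$ and equals $1$ for $u\ge R_0+1$. For $u\ge R_0+1$, direct differentiation gives
$$(m+1)\chi_R'+2u\chi_R''\ge0,\qquad0\le\chi_R''\le Cu^{-m/2-2}.$$
By (1), the integrand of (4) on this region is at least
$$-\chi_R''\,\delta E\,c\ \ge\ -C\delta E^{-m/2}.$$
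The region $R_0\le E\le R_0+1$ contributes $O(1)$. By (3) and Step 2, $\Delta\mathcal J_R\ge-C$ on our disc, with $C$ independent of $R$.

On the other hand,
$$\mathcal J_R=-\int\chi_R'\mathcal A\,du=\int_{R_0+1}^\infty u^{-m/2}\mathcal A(u)\,\psi(u/R)\,\frac{du}u+O(1).$$
So $\mathcal J_R/\log R\to\Theta$ pointwise and boundedly. It follows that $\Delta\Theta\ge0$.

By Steps 2 and 3 and the maximum principle, $\Theta\le0$ almost everywhere on $M$. This contradicts (3). ∎

*Proof of Theorem A.* By induction on $n$, we may assume that every proper free factor has virtually unipotent image. Passing to composition factors, we may also assume that $\rho$ is irreducible. By §2.1, $[\rho]\in Y$ for some $N$. By Proposition 5.1, its $\Gamma$-orbit is finite.

The function $\sum_{x\in\Gamma[\rho]}E(x,\tau)$ descends to $M$. It is subharmonic by Lemma 4.3, applied with $X^\circ$ a point. It tends to zero at the punctures by Lemma 4.1. Hence it vanishes identically.

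The harmonic metric of $\rho$ therefore has $\Psi=0$, so $\rho$ is unitary. A unitary virtually unipotent group is finite, so every proper free factor has finite image. Proposition 3.1 shows that $\rho(F_n)$ is finite. ∎

## 6. Proofs of Theorems B, C and E

*Proof of Theorem B.* By inducing, we may assume that $\Delta=\mathrm{Aut}(F_n)$. We may also assume that $k$ is the algebraic closure of a finitely generated field. Write $\iota_u$ for conjugation by $u$, and put $\rho(u)=\Phi(\iota_u)$.

Let $F_n=A*\langle z\rangle$. We first show that $\rho(A)$ is virtually unipotent. The argument applies a translation-length computation, of the kind used by Gersten and Bridson, to the relation underlying [FP].

Fix an absolute value on $k$. For commuting invertible matrices $g,h$, put
$$\langle g,h\rangle=\sum_j\log|g_{jj}|\,\log|h_{jj}|,$$
computed in a simultaneous triangularization. For fixed $h$, this is a homomorphism in $g$ on the centralizer of $h$. Indeed, it equals $\sum_\alpha\log|\alpha|\,\log|\det(g|_{V_\alpha})|$, where $V_\alpha$ runs over the generalized eigenspaces of $h$.

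For $u\in A$, let $\theta_u$ be the automorphism fixing $A$ pointwise and sending $z$ to $uz$. It commutes with $\iota(A)$, and
$$\iota_z\theta_u\iota_z^{-1}=\iota_u^{-1}\theta_u.$$
So $\Phi(\theta_u)$ and $\rho(u)^{-1}\Phi(\theta_u)$ have the same spectrum. This gives
$$\langle\rho(u),\rho(u)\rangle=2\langle\rho(u),\Phi(\theta_u)\rangle.$$
For $u\in[A,A]$, the right side vanishes. The eigenvalues of $\rho(u)$ then have modulus one for every absolute value, so they are roots of unity.

Let $\bar\rho$ be the semisimplification of $\rho|_A$. By Clifford's theorem and §2.1, $\bar\rho([A,A])$ is finite. Since $\bar\rho(A)$ is finitely generated, its centre has finite index. Let $x,y$ be distinct members of a basis of $A$, and choose $e>0$ with $\bar\rho(x^e)$ central. The elements $x^{ej}y$, for $j\in\mathbb Z$, are primitive, so their images under $\rho$ are all conjugate. Therefore the eigenvalues of $\bar\rho(x^e)$ are roots of unity. By Schur's lemma it has finite order. Thus $\bar\rho(A)$ has finite abelianization, and is finite.

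In characteristic zero, embed $k$ in $\mathbb C$ and apply Theorem A. In positive characteristic, finitely generated unipotent groups are finite, so all proper free factors have finite image. The composition factors of $\rho$ are permuted by $\mathrm{Aut}(F_n)$. Proposition 3.1 shows that each has finite image. This proves the first assertion.

For the second, it suffices to treat an irreducible $\rho$ with finite orbit. By Schur's lemma, its conjugation action on $\mathrm{End}(k^d)$ extends to a finite-index subgroup of $\mathrm{Aut}(F_n)$. By the first assertion, all ratios of eigenvalues of each $\rho(u)$ are roots of unity. The character $\det\rho$ has finite $\mathrm{GL}_n(\mathbb Z)$-orbit, hence finite order. So all eigenvalues are roots of unity, and §2.1 applies. ∎

*Proof of Theorem C.* Every simple group $S$ of Lie type of rank at most $r$ embeds in some $\mathrm{GL}_d(k)$, with $d$ depending only on $r$. Suppose $S$ is a characteristic quotient of $F_n$.

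The subgroup $\mathrm{SAut}(F_n)$ of automorphisms acting with determinant one on $\mathbb Z^n$ is perfect, and $\mathrm{Out}(S)$ is solvable. So $\mathrm{SAut}(F_n)$ acts on $S$ by inner automorphisms. This gives a homomorphism $\mathrm{SAut}(F_n)\to S$ extending the quotient map on $\mathrm{Inn}(F_n)=F_n$.

If $n\ge5$, the alternating group permuting a basis embeds in $S$. Otherwise it would act trivially, and $S$ would be cyclic. Hence $n$ is bounded in terms of $d$.

Now fix $n$, and suppose there are infinitely many such groups $S_i$. An ultraproduct of their representations is a $d$-dimensional representation of $\mathrm{SAut}(F_n)$ over a field. By Theorem B, a finite-index subgroup $F'\le F_n$ has nilpotent image. Nilpotence of a given class is expressed by finitely many relations among generators of $F'$. So $F'$ has nilpotent image in infinitely many $S_i$. These simple groups have proper subgroups of index at most $[F_n:F']$, which bounds their orders. This is a contradiction. ∎

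*Proof of Theorem E.* We use [AG, Corollary 1.4]: if $H\le\mathrm{GL}_d(\mathbb C)$ is generated by unipotent matrices and a coset $gH$ consists of unipotent matrices, then $H$ is unipotent.

If $F_n=A*\langle z\rangle$, every element of $zA$ is primitive. So $\rho(A)$ is unipotent. By Theorem A, the semisimplification of $\rho$ has finite image. That image is generated by unipotent matrices, so it is trivial. ∎

## 7. Proof of Theorem D

We use two classical facts. A compact Lie group has only countably many conjugacy classes of closed subgroups. In a compact connected semisimple group, generating a dense subgroup is an open condition on tuples [Ku, Ge1].

Let $\mathcal O\subset K^n$ be the closure of the orbit of $\rho\in\mathrm{Epi}$. It has the following property.

> $(\ast)$ If $(g_1,\dots,g_n)\in\mathcal O$ and $i,j,l$ are distinct, then replacing $g_l$ by $hg_l$, for any $h\in\overline{\langle g_i,g_j\rangle}$, gives another point of $\mathcal O$.

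For a finitely generated $B\le F_n$ and a closed $H\le K$, the points of $\mathcal O$ that map $B$ into a conjugate of $H$ form a closed set. There are countably many such sets. By Baire's theorem, we may choose $\sigma\in\mathcal O\cap\mathrm{Epi}$ outside all their boundaries in $\mathcal O$. Then:

> $(\ast\ast)$ For each finitely generated $B$, all points of $\mathcal O$ sufficiently near $\sigma$ map $B$ into a conjugate of $\overline{\sigma(B)}$.

Let $(g_1,\dots,g_n)$ be the image under $\sigma$ of any basis. Let $\mathfrak h_{ij}$ be the Lie algebra of $H_{ij}=\overline{\langle g_i,g_j\rangle}$. Elements of $K$ act on $\mathfrak k$ by the adjoint action, preserving an inner product.

**Step 1: $(1-g_j)\mathfrak h_{ij}\subset\mathfrak h_{jl}$ for distinct $i,j,l$.**

Take $\xi\in(1-g_j)\mathfrak h_{ij}$, and put $H=H_{jl}$ and $\mathfrak h=\mathfrak h_{jl}$. By $(\ast)$ and $(\ast\ast)$, for small $t$ the elements $g_j$ and $e^{t\xi}g_l$ have a common fixed point $p_t\in K/H$. Along a sequence $t\to0$, these points converge to a point fixed by $H$, that is, a point of $N_K(H)/H$. After a right translation, we may assume that the limit is the identity coset.

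Write $p_t=\exp(\eta_t)H$ with $\eta_t\in\mathfrak h^\perp$ small. Let $\bar\xi$ be the projection of $\xi$ to $\mathfrak h^\perp$. The fixed-point equations give
$$g_j\eta_t=\eta_t,\qquad(1-g_l)\eta_t=t\bar\xi+o(t).$$
Since linear subspaces are closed, $\bar\xi=(1-g_l)\eta$ for some $g_j$-fixed $\eta\in\mathfrak h^\perp$. From $|\eta-\bar\xi|=|g_l\eta|=|\eta|$ we get
$$|\bar\xi|^2=2\langle\eta,\bar\xi\rangle=2\langle\eta,\xi\rangle=0.$$
The last equality holds because $g_j$-fixed vectors are orthogonal to the image of $1-g_j$. So $\xi\in\mathfrak h$.

**Step 2: all the $\mathfrak h_{ij}$ equal a single ideal.**

The operator $1-g_j$ is semisimple. So Step 1 shows that $\mathfrak m_j=(1-g_j)\mathfrak h_{ij}$ does not depend on $i\ne j$. Put $\mathfrak m=\sum_j\mathfrak m_j$. Since $\mathfrak m_i\subset\mathfrak h_{ij}$, we have $(1-g_j)\mathfrak m\subset\mathfrak m_j$. Thus $\mathfrak m$ is invariant under a dense subgroup, and is an ideal.

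Let $\mathfrak s\subset\mathfrak m$ be a simple ideal, and choose $j$ such that $g_j$ acts nontrivially on it. The subalgebra generated by $(1-g_j)\mathfrak s$ is normalized by both summands of $\mathfrak s=\mathfrak s^{g_j}\oplus(1-g_j)\mathfrak s$. It is therefore all of $\mathfrak s$. So $\mathfrak s\subset\mathfrak h_{ij}$ for all $i\ne j$.

By $(\ast)$, any other $g_l$ can now be multiplied by any element of $\exp\mathfrak s$ within $\mathcal O$. By $(\ast\ast)$, applied to a cyclic subgroup, $g_l$ also acts nontrivially on $\mathfrak s$. The previous paragraph thus applies to every index, and $\mathfrak m\subset\mathfrak h_{ij}$ for all pairs.

Let $\bar K$ be the adjoint group of $\mathfrak k/\mathfrak m$, and use bars for images in it. Both $\bar g_i$ and $\bar g_j$ act trivially on $\bar{\mathfrak h}_{ij}$. The Lie algebra of $\overline{\langle\bar g_i\rangle}$ is therefore fixed by every $\bar g_j$, so it is zero. Hence each $\bar g_i$ has finite order.

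The identity component of $\bar H_{ij}$ is central, so the centre of $\bar H_{ij}$ has finite index $e$. The transfer $g\mapsto g^e$ is a continuous homomorphism to that centre. Its image is finite, because $\bar g_i$ and $\bar g_j$ have finite order. So $\bar H_{ij}$ is finite, and $\mathfrak h_{ij}=\mathfrak m$.

**Step 3: proof of (1).**

An elementary Nielsen move changes only one basis element, so it leaves a pair unchanged. Hence $\mathfrak m$ is the same for all bases. Every free factor of rank two therefore has finite image in $\bar K$. By Theorem A, so does $F_n$. This image is dense, so $\bar K$ is trivial and $H_{12}=K$.

Dense generation is open, and $\sigma$ lies in the closure of the orbit of $\rho$. So the first two entries of some point of that orbit generate a dense subgroup. This proves (1).

**Step 4: proofs of (2) and (3).**

These follow from (1) by the usual redundancy argument; compare [Ge1, Ge2]. If $(g,h)$ generates a dense subgroup, then so does $(g,y)$ for Haar-almost every $y$. Indeed, a proper closed subgroup fixes a nonzero vector in some nontrivial irreducible representation. For each of these countably many representations, having such a vector is a real-analytic condition on $y$, and it fails at $y=h$. For the same reason, almost every pair generates a dense subgroup.

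By (1) and $(\ast)$, $\mathcal O$ contains $\{(g_1,g_2)\}\times K^{n-2}$. Applying $(\ast)$ with a generic third entry shows that it contains $\{g_1\}\times K^{n-1}$. Applying it with generic second and third entries gives $\mathcal O=K^n$. This proves (2).

Let $\mu$ be an invariant probability measure on $\mathrm{Epi}$. Let $O_{ij}$ be the open set where the $i$-th and $j$-th entries generate a dense subgroup. For $l\ne i,j$, disintegrate $\mu|_{O_{ij}}$ over all coordinates except the $l$-th. The conditional measures are invariant under a dense subgroup, so they are Haar.

It follows that $O_{ij}\subset O_{il}$ up to a $\mu$-null set. So all the $O_{ij}$ agree up to null sets. Each elementary Nielsen move preserves one of them, and their translates cover $\mathrm{Epi}$ by (1). Hence each has full measure. Thus $\mu$ is translation-invariant in every coordinate, which proves (3). ∎

## References

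- [AG] N. Avni, T. Gelander, *Cosets with constant characteristic polynomial*, arXiv:2609.27204.
- [AGa] N. Avni, S. Garion, *Connectivity of the product replacement graph of simple groups of bounded Lie rank*, J. Algebra 320 (2008).
- [BK] F. Bogomolov, L. Katzarkov, *Complex projective surfaces and infinite groups*, Geom. Funct. Anal. 8 (1998).
- [BPS] M. Boggi, A. Putman, N. Salter, *Generating the homology of covers of surfaces*, Bull. London Math. Soc. 56 (2024).
- [CDM] S. Cantat, C. Dupont, F. Martin-Baillon, *Rigidity of the dynamics of Aut(Fₙ) on representations into a compact group*, arXiv:2603.09456.
- [CLT] W. Chen, A. Lubotzky, P. H. Tiep, *Finite simple characteristic quotients of the free group of rank 2*, 2025.
- [Co] K. Corlette, *Archimedean superrigidity and hyperbolic geometry*, Ann. of Math. 135 (1992).
- [CV] T. Cohen, I. Vigdorovich, *On the maximal size of irredundant generating sets in Lie groups and algebraic groups*, arXiv:2603.09640.
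- [DY] Y. Deng, K. Yamanoi, *Linear Shafarevich conjecture in positive characteristic, hyperbolicity and applications*, arXiv:2403.16199.
- [DYK] Y. Deng, K. Yamanoi, L. Katzarkov, *Reductive Shafarevich conjecture*, arXiv:2306.03070.
- [FP] E. Formanek, C. Procesi, *The automorphism group of a free group is not linear*, J. Algebra 149 (1992).
- [Ge1] T. Gelander, *On deformations of Fₙ in compact Lie groups*, Israel J. Math. 167 (2008).
- [Ge2] T. Gelander, *Aut(Fₙ) actions on representation spaces*, arXiv:2212.11857.
- [GL] F. Grunewald, A. Lubotzky, *Linear representations of the automorphism group of a free group*, arXiv:math/0606182.
- [Ha] L. Hanany, *The Yang–Baxter equation and characteristic finite simple quotients of the free group of rank 2*, arXiv preprint, 2025.
- [Hi] N. Hitchin, *The self-duality equations on a Riemann surface*, Proc. London Math. Soc. 55 (1987).
- [KS] N. Korevaar, R. Schoen, *Global existence theorems for harmonic maps to non-locally compact spaces*, Comm. Anal. Geom. 5 (1997).
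- [Ku] M. Kuranishi, *On everywhere dense imbedding of free groups in Lie groups*, Nagoya Math. J. 2 (1951).
- [LL] A. Landesman, D. Litt, *Canonical representations of surface groups*, arXiv:2205.15352.
- [Lu] A. Lubotzky, *Dynamics of Aut(Fₙ) actions on group presentations and representations*, arXiv:1109.0155.
- [PP] V. Platonov, A. Potapchik, *New combinatorial properties of linear groups*, J. Algebra 235 (2001).
- [To] D. Toledo, *Hermitian curvature and plurisubharmonicity of energy on Teichmüller space*, Geom. Funct. Anal. 22 (2012).
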